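\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{mdframed,xcolor}
\usepackage[shortlabels]{enumitem}
\setlist{noitemsep,topsep=3pt,parsep=3pt}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\renewcommand{\paragraph}[1]{\par\medskip\noindent\textbf{#1}:}
\newenvironment{algo}[1]{\begin{mdframed}[hidealllines=true,backgroundcolor=gray!15,nobreak=true]\textbf{#1}}{\end{mdframed}}

\title{Hypergraph MIS in $O(r\log\log n)$ Massively Parallel Rounds\\ and $\Theta(r\log\log n)$ Streaming Passes}
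\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With near-linear memory, a maximal independent set (MIS) of a graph can be found in $O(\log\log n)$ rounds of Massively Parallel Computation (MPC), and it takes $\Theta(\log\log n)$ passes over a stream. We show that the doubly logarithmic bound holds for hypergraphs, and we determine the price of the rank $r$ in the streaming model.
\begin{itemize}
\item An MIS of a hypergraph with polynomially many edges can be computed in $O(r\log\log n)$ MPC rounds with $O(n)$ words per machine. Simulating the parallel algorithm of Harris [TALG'19] takes $(\log n)^{O(2^r)}$ rounds.
\item An MIS can be computed in $O(r\log\log n)$ passes and $n(\log n)^{O(r^3)}$ space. This is a semi-streaming algorithm for every fixed rank.
\item For $2\le r\le(\log n)^{1/20}$, every streaming algorithm with space $n2^{\sqrt{\log n}}$ needs $\Omega(r\log\log n)$ passes. Our number of passes is thus optimal in both $r$ and $n$. The case $r=2$ gives a short proof of the lower bound of Assadi et al.\ [STOC'24].
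\end{itemize}
\end{abstract}

\section{Introduction}

Many problems that take logarithmic time in the classical parallel models become exponentially faster once a machine can store one word per vertex. A prominent example is due to Ghaffari, Gouleakis, Konrad, Mitrovi\'c and Rubinfeld~\cite{GGKMR}, who compute a maximal independent set (MIS) of a graph in $O(\log\log n)$ rounds of the Massively Parallel Computation (MPC) model. Their algorithm relies on a sparsification property: after the greedy algorithm has processed a random $p$-fraction of the vertices, only $\tilde O(n/p)$ edges remain.

In this paper, the constraints may involve more than two vertices. A set of vertices of a hypergraph is \emph{independent} if it contains no edge, and the \emph{rank} $r$ is the largest size of an edge. Hypergraph MIS expresses the search for a maximal object that avoids an explicit list of forbidden configurations. By complementation, it is also the problem of finding a minimal hitting set.

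The sparsification property fails already for $r=3$. Split the vertices into $n/2$ pairs, and let every pair together with any third vertex be an edge. After a random half of the vertices has been processed, $\Theta(n^2)$ edges remain among the vertices that can still be added. We show that a different quantity does decrease at the right speed, and we use it to obtain doubly logarithmic algorithms for every fixed rank.

\subsection{The Models}

The input is a hypergraph $H=(V,E)$ with $n$ vertices and $m$ nonempty edges, each of size at most $r$, where $r\ge2$.

\subsubsection{The MPC model}
In the MPC model~\cite{KSV,GSZ}, the edges are initially spread over polynomially many machines. Each machine has $O(n)$ words of $O(\log n)$ bits. A round consists of local computation followed by an exchange of messages, in which a machine sends and receives $O(n)$ words. In this model we assume $m\le\poly(n)$, which is automatic for fixed $r$.

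\subsubsection{The streaming model}
A streaming algorithm reads the list of edges several times, in an order chosen by an adversary. After the last pass it computes its output from its memory. We measure space in bits. An algorithm that uses $n\polylog n$ space is called a \emph{semi-streaming} algorithm~\cite{FKMSZ}.

\subsection{Related Work}

\paragraph{MIS in graphs}
The sparsification property of randomized greedy MIS is due to Ahn et al.~\cite{ACGMW}, who obtained an $O(\log\log n)$-pass semi-streaming algorithm from it. Ghaffari et al.~\cite{GGKMR} and Konrad~\cite{Kon} gave $O(\log\log\Delta)$-round algorithms for MPC and the Congested Clique. Assadi, Konrad, Naidu and Sundaresan~\cite{AKNS} proved that $t$ passes require $n^{1+1/(2^t-1)-o(1)}$ space, and that $\Omega(\log\log n)$ passes are necessary in semi-streaming. In the Congested Clique, constant-round algorithms are known for several graph families~\cite{CEFH}. A superconstant lower bound for unrestricted MPC algorithms would imply new circuit lower bounds~\cite{RVW}.

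\paragraph{MIS in hypergraphs}
Karp and Ramachandran~\cite{KR} asked for the parallel complexity of this problem. The algorithm of Karp, Upfal and Wigderson~\cite{KUW} uses $O(\sqrt n)$ iterations for any rank. For fixed rank, Beame and Luby~\cite{BL} and Kelsen~\cite{Kel} achieved polylogarithmic time. Bercea et al.~\cite{BGHS} extended that analysis to slowly growing rank, and Harris~\cite{Har} improved the time to $(\log n)^{O(2^r)}$. Distributed algorithms are studied in~\cite{KNPR}. We know of no published MPC or streaming algorithm that uses near-linear memory and $o(\log n)$ rounds or passes, even for $r=3$.

\subsection{Our Contributions}

Our first result, proved in Section~\ref{sec:mpc}, is an MPC algorithm. Let $\Delta\ge4$ be an upper bound on the number of edges that contain any one vertex.

\begin{theorem}\label{thm:mpc}
An MIS of a hypergraph of rank $r$ with $\poly(n)$ edges can be computed, with high probability, in $O(r\log\log\Delta)$ MPC rounds with $O(n)$ words per machine. If $r\le\log n$, a total memory of $O(2^r(rm+n)\log n)$ words suffices.
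\end{theorem}

A phase of this algorithm compares edges with one another, which a single pass over a stream cannot do. In Section~\ref{sec:stream} we give a different simulation that needs only one pass per phase.

\begin{theorem}\label{thm:stream}
An MIS of a hypergraph of rank $r$ can be computed, with high probability, in $O(r\log\log n)$ passes and $n(\log n)^{O(r^3)}$ space.
\end{theorem}

In Section~\ref{sec:lower} we prove a tradeoff between passes and space. A hypergraph is \emph{$r$-uniform} if all its edges have size $r$.

\begin{theorem}\label{thm:lower}
Let $r\ge2$, $t\ge1$ and $b\le n$ be integers with $\log b\ge(4rt^2\log r)^2$, and let
\[
 \delta=\frac{1}{(r/(r-1))^t-1}.
\]
Every $t$-pass algorithm that finds an MIS with probability at least $2/3$ needs space
\[
 n\cdot b^{\delta}\cdot2^{-O(r^2t^2\log r\cdot\sqrt{\log b})},
\]
even on $r$-uniform hypergraphs whose connected components have at most $b$ vertices.
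\end{theorem}

For fixed $r$ and $t$, the choice $b=n$ gives the bound $n^{1+\delta-o(1)}$. Together, the last two theorems settle the pass complexity.

\begin{corollary}\label{cor:tight}
For $2\le r\le(\log n)^{1/20}$, the number of passes needed to find an MIS of a hypergraph of rank $r$ in space $n2^{\sqrt{\log n}}$ is $\Theta(r\log\log n)$. For every fixed $r$, the same holds for semi-streaming algorithms. The lower bound holds even when $m\le n^2$.
\end{corollary}

The constants in the numbers of rounds and passes do not depend on $r$. Our lower bound is for streaming algorithms. It does not decide whether unrestricted MPC algorithms can find an MIS in $o(\log\log n)$ rounds, and that question remains open for graphs as well.

\subsection{Our Techniques}

\paragraph{Counting minimal edges}
Both algorithms simulate the greedy algorithm in a random order. We count only the inclusion-minimal edges of the residual hypergraph, which we call \emph{circuits}. A proper subset of a circuit can be moved into the processed prefix without changing any other decision. After the move, it lies in every edge that blocks the rest of the circuit, and at most $2^r$ sets can do so. This bounds the expected number of circuits. The argument is related to the double counting in the sampling lemmas of Clarkson~\cite{Cla} and G\"artner and Welzl~\cite{GW}.

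\paragraph{Finding circuits in one pass}
A streaming algorithm cannot tell whether the current edge is minimal. We store an edge unless one of its large subsets already has too many stored supersets. Caps of this kind appear in streaming kernels for hitting set~\cite{FK} and in the container method~\cite{BMS,ST}. We show that they never discard a circuit, provided that all circuits of at most half the size are already known. We then measure size by how far in the future the vertices arrive. With this measure, the circuits found in one pass determine the small circuits needed by the next.

\paragraph{Lower bound}
We follow the hierarchical embedding approach of~\cite{AKNS}, including their device of joining the unwanted vertices of several copies. Their graphs are replaced by families of polynomial curves, built with Behrend's sphere argument~\cite{Beh} in the spirit of~\cite{RS,AS}. On roughly $N$ points, these families can hide roughly $N^{r-1}$ alternatives. This is the source of the factor $r$. The communication argument is a direct hybrid argument for a variant of tree pointer jumping~\cite{CCM}.

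\section{Preliminaries}

\paragraph{Notation}
We write $[k]=\{1,\dots,k\}$, and $\log$ is to base two. ``With high probability'' (w.h.p.) means with probability at least $1-n^{-c}$, for any constant $c\ge1$ fixed in advance. We assume that $n$ is sufficiently large.

\paragraph{MPC primitives}
On $\poly(n)$ words of data, sorting and prefix sums take $O(1)$ rounds~\cite{GSZ}. A message of $O(n)$ words can also be copied to $\poly(n)$ machines in $O(1)$ rounds: cut it into pieces of $\sqrt n$ words and spread each piece along a tree of fan-out $\sqrt n$. Reversing this process computes the coordinatewise OR of $\poly(n)$ such messages.

\paragraph{Relevant concentration bounds}
Besides the Chernoff bound, we use the following tail bound for polynomials. Its proof is the moment argument of Janson, Oleszkiewicz and Ruci\'nski~\cite{JOR}.

\begin{lemma}\label{lem:tail}
Let $(\xi_v)$ be independent random variables in $[0,1]$ with $\E\xi_v\le\mu$. Let $\cD$ be a family of sets of size at most $r$, and suppose that
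\[
 \sum_{D\in\cD:\,D\supseteq A}\mu^{|D\setminus A|}\le B
\]
for every set $A$, including $A=\emptyset$. Then, for every integer $\kappa\ge1$, the sum $Y=\sum_{D\in\cD}\prod_{v\in D}\xi_v$ satisfies $\Pr[Y>2(r\kappa)^rB]\le2^{-\kappa}$.
\end{lemma}

\begin{proof}
Since $\xi_v^j\le\xi_v$ for $j\ge1$, we have $\E Y^\kappa\le\sum_{D_1,\dots,D_\kappa}\mu^{|D_1\cup\dots\cup D_\kappa|}$. A set $W$ of size at most $r(\kappa-1)$ has at most $(|W|+1)^r\le(r\kappa)^r$ subsets of size at most $r$. Grouping the sets $D$ by $A=D\cap W$ gives $\sum_D\mu^{|D\setminus W|}\le(r\kappa)^rB$. Summing over $D_\kappa,\dots,D_1$ in turn, we get $\E Y^\kappa\le((r\kappa)^rB)^\kappa$. Now apply Markov's inequality.
\end{proof}

\section{Maximal Independent Set in MPC}\label{sec:mpc}

\subsection{Randomized Greedy Algorithm for Hypergraphs}

\begin{algo}{Randomized greedy MIS}
\begin{itemize}
\item[-] Give each vertex an independent uniform \emph{arrival time} in $(0,1)$.
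\item[-] Consider the vertices in order of arrival. Accept a vertex if it forms an independent set together with the vertices accepted so far, and reject it otherwise.
\end{itemize}
\end{algo}

The accepted vertices form an MIS. Let $I_p$ be the set of vertices accepted by time $p$, and let $R_p$ be the set of vertices that arrive after time $p$. The \emph{history at time $p$} consists of the arrival times of the vertices outside $R_p$. Given the history, the remaining arrival times are independent and uniform in $(p,1)$.

A set $T\subseteq R_p$ is \emph{free} at time $p$ if $I_p\cup T$ is independent. A \emph{circuit} at time $p$ is an inclusion-minimal subset of $R_p$ that is not free. If an edge $e$ is contained in $I_p\cup R_p$, we call $e\setminus I_p$ its \emph{residual} at time $p$.

\begin{observation}\label{obs:basic}
Let $p\le q$.
\begin{enumerate}[(a)]
\item The circuits at time $p$ are the inclusion-minimal residuals at time $p$. In particular, they are nonempty and have size at most $r$.
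\item A vertex $v\in R_p$ is rejected if and only if some circuit at time $p$ consists of $v$ and vertices accepted before $v$.
\item Every circuit $C$ at time $q$ has a \emph{parent}: a circuit $C'$ at time $p$ with $C\subseteq C'\subseteq C\cup I_q$.
\end{enumerate}
\end{observation}

\begin{proof}
A subset of $R_p$ is not free exactly when it contains a residual, which gives (a). For (b), the vertices of $R_p$ accepted before $v$ form a free set, and $v$ is rejected exactly when adding it makes this set contain a circuit. For (c), the set $C\cup(I_q\setminus I_p)$ is not free at time $p$, so it contains a circuit $C'$ at that time. The set $C'\setminus I_q\subseteq C$ is not free at time $q$, so it equals $C$.
\end{proof}

\subsection{Simulation in $O(r\log\log\Delta)$ Rounds}

Let $p_0=0$, $p_1=1/\Delta$, and
\[
 p_{i+1}=\min\bigl\{1,\ p_i\cdot\max\{2,1/p_i\}^{1/r}\bigr\}\qquad(i\ge1).
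\]
\emph{Batch} $i$ consists of the vertices that arrive in $(p_i,p_{i+1}]$. One machine, the \emph{leader}, draws the arrival order and the batches and announces them. Then the following phase is executed for $i=0,1,\dots$, as long as $p_i<1$.

\begin{algo}{Phase $i$}
\begin{enumerate}[(1)]
\item The leader announces $I_{p_i}$. Each machine forms the residuals of its edges at time $p_i$, and keeps those contained in batch $i$.
\item Discard duplicates and all residuals that are not inclusion-minimal.
\item Sort the remaining sets by the arrival of their last vertex. Send them to the leader in this order, $\Theta(n)$ words per round.
\item On receiving a set, the leader rejects its last vertex if none of its other vertices has been rejected. It then forgets the set. At the end of the phase, it accepts the vertices of the batch that were not rejected.
\end{enumerate}
\end{algo}

By Observation~\ref{obs:basic}(a), the sets sent to the leader are the circuits at time $p_i$ that lie in batch $i$. When such a set arrives, the decisions on all its vertices but the last are final. By Observation~\ref{obs:basic}(b), the leader therefore computes $I_{p_{i+1}}$.

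Step (2) takes $O(1)$ rounds. Number the residuals, pack them into blocks of $O(n)$ words, and assign a machine to each pair of blocks. This machine marks every residual for which it sees a proper subset, or an equal set with a smaller number. An OR combines the marks. If $r\le\log n$, we can instead list all subsets of every residual and look them up by sorting. This uses $O(2^r(rm+n))$ words in total.

\subsection{Analysis}

The following lemma is the basis of both of our algorithms.

\begin{lemma}[Insertion lemma]\label{lem:insert}
Let $0\le\tau<p<1$, and condition on any history at time $\tau$. Let $S$ be a set of vertices with $1\le|S|\le r$, and let $j\ge0$. The expected number of circuits $C\supseteq S$ at time $p$ with $|C\setminus S|=j$ is at most
\[
 \Pr[S\subseteq R_p]\cdot\binom{r-|S|}{j}\left(\frac{1-p}{p-\tau}\right)^j.
\]
\end{lemma}

\begin{proof}
We may assume $S\subseteq R_\tau$. For a set $D\subseteq R_\tau\setminus S$ of size $j$, define two events.
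\begin{itemize}
\item $A_D$: the set $S\cup D$ is a circuit at time $p$.
\item $B_D$: we have $S\subseteq R_p$, the set $I_p\cup S$ contains an edge, and every edge inside $I_p\cup S$ contains $S\cup D$.
\end{itemize}
We claim that
\begin{equation}\label{eq:move}
 \Pr[A_D]\le\left(\frac{1-p}{p-\tau}\right)^j\Pr[B_D].
\end{equation}
Fix the arrival times of all vertices outside $S\cup D$. Let $J$ be the output of the greedy algorithm on those of them that arrive by time $p$. The event $A_D$ requires the following property, which is now determined:
\[
 J\cup S\cup D\text{ contains an edge, and every edge inside it contains }S\cup D. \tag{$*$}
\]
Suppose that $(*)$ holds. Then $A_D$ is the event that all of $S\cup D$ arrives after time $p$. Moreover, $J\cup D$ is independent, because $S$ is nonempty.

Now let $S$ arrive after time $p$ and let $D$ arrive during $(\tau,p]$. We show by induction along the arrival order that $I_p=J\cup D$. A vertex of $J\cup D$ is accepted, since together with the earlier accepted vertices it forms a subset of the independent set $J\cup D$. Any other vertex that arrives by time $p$ completes an edge with earlier vertices of $J$, so it is still rejected. Thus $I_p=J\cup D$, and $B_D$ holds by $(*)$. Comparing the probabilities of the two placements of $D$ proves~\eqref{eq:move}.

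Finally, consider any outcome in which some event $B_D$ holds, and fix an edge $e\subseteq I_p\cup S$. This edge contains $S$, and every $D$ for which $B_D$ holds is a subset of $e\setminus S$. Hence at most $\binom{r-|S|}{j}$ of the events $B_D$ hold at once, and none holds unless $S\subseteq R_p$. Summing~\eqref{eq:move} over $D$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:batch}
Let $0<p<q\le1$. The circuits at time $p$ whose vertices all arrive by time $q$ have expected total size at most $n(q-p)(q/p)^{r-1}$.
\end{corollary}

\begin{proof}
Given the history at time $p$, the vertices of $R_p$ arrive by time $q$ independently, each with probability $(q-p)/(1-p)$. We count each circuit once for each of its vertices $v$. Lemma~\ref{lem:insert}, with $\tau=0$ and $S=\{v\}$, bounds the expectation by
\[
 n\sum_{j=0}^{r-1}(1-p)\binom{r-1}{j}\left(\frac{1-p}{p}\right)^j\left(\frac{q-p}{1-p}\right)^{j+1}
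 =n(q-p)\left(1+\frac{q-p}{p}\right)^{r-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mpc}]
Let $Z_i$ be the total size of the sets sent to the leader in phase $i$. This phase takes $O(1+Z_i/n)$ rounds. For the first phase,
\[
 \E Z_0\le\sum_{e\in E}|e|\,p_1^{|e|}\le n\Delta p_1=n.
\]
For $i\ge1$, Corollary~\ref{cor:batch} gives $\E Z_i\le np_i(p_{i+1}/p_i)^r\le2n$.

In each phase $i\ge1$, the value $\log(1/p_i)$ is multiplied by at most $1-1/r$. Hence $p_i\ge1/2$ after $O(r\log\log\Delta)$ phases, and $p_i=1$ after at most $r$ more. The simulation therefore always outputs the randomized greedy MIS, and its expected number of rounds is $O(r\log\log\Delta)$.

Run $O(\log n)$ independent copies on disjoint groups of machines, and output the result of one that finishes first. By Markov's inequality, w.h.p.\ some copy finishes within twice the expected number of rounds. The copies multiply the total memory by $O(\log n)$.
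\end{proof}

\section{Maximal Independent Set in Streams}\label{sec:stream}

In this section we prove Theorem~\ref{thm:stream}. If $r>\sqrt{\log n}$, the allowed space suffices to store the entire input. We therefore assume $r\le\sqrt{\log n}$.

\subsection{A First Attempt}

To run a phase of the MPC algorithm on a stream, we could collect the circuits of size one in a first pass, those of size two in a second pass, and so on. A residual of size $s$ is a circuit exactly when it contains no smaller circuit, so only circuits are ever stored. This takes $r$ passes per phase and $O(r^2\log\log n)$ passes in total.

To remove the extra factor of $r$, we make two changes. First, one pass will double the size up to which we know the circuits. Second, we will use a notion of size for which half of this knowledge survives the move to the next phase.

\subsection{The Simulation in $O(r\log\log n)$ Passes}

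We use a new schedule. Let $p_0=n^{-c-3}$, and for $\ell\ge0$ let
\[
 N_\ell=\max\bigl\{2,\ \min\{1/p_\ell,n\}^{1/(5r)}\bigr\},\qquad p_{\ell+1}=\min\{1,N_\ell p_\ell\}.
\]
The sequence $N_\ell$ is nonincreasing, and
\begin{equation}\label{eq:schedule}
 p_{\ell+k}\le p_\ell N_\ell^k,\qquad p_\ell N_\ell^{5r}\le2^{5r},\qquad N_\ell^{5r}\le n.
\end{equation}
The \emph{level} of a vertex is the least $\ell$ such that it arrives by time $p_\ell$. The algorithm stores the arrival order and the levels. For $T\subseteq R_{p_\ell}$, the \emph{height} of $T$ is
\[
 h_\ell(T)=\sum_{v\in T}\bigl(\operatorname{level}(v)-\ell\bigr).
\]
Every term of this sum is at least one. We also fix the parameters
\[
 \kappa=\lceil(r+c+3)\log n\rceil,\qquad \lambda=(2r\kappa)^r,\qquad
 \Lambda=\lambda(2\lambda)^r,\qquad G_\ell=\lceil2^{r+3}\Lambda N_\ell\rceil.
\]
Note that $\Lambda=(\log n)^{O(r^2)}$. The algorithm maintains the following invariant.
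\begin{quote}
Before pass $\ell$, it knows $I_{p_\ell}$ and the family $\cK_\ell$ of all circuits $C$ at time $p_\ell$ with $h_\ell(C)\le r$.
\end{quote}
It starts with $I_{p_0}=\emptyset$ and $\cK_0=\emptyset$, and performs pass $\ell$ for $\ell=0,1,\dots$, as long as $p_\ell<1$.

\begin{algo}{Pass $\ell$}
\begin{enumerate}[(1)]
\item Start with an empty family $\cF$. Call a set $T$ with $r<h_\ell(T)\le2r$ \emph{full} if $\cF$ contains at least $G_\ell^{\,2r-h_\ell(T)}$ proper supersets of $T$.
\item For each edge in the stream that has a residual $f$ at time $p_\ell$, add $f$ to $\cF$ if it is not already there and
\begin{enumerate}[(a)]
\item $h_\ell(f)\le2r$,
\item $f$ contains no member of $\cK_\ell$, and
\item no proper subset of $f$ is full.
\end{enumerate}
\item After the pass, go through the vertices of level $\ell+1$ in order. Reject a vertex if it completes a member of $\cK_\ell$ together with accepted vertices, and accept it otherwise. This gives $I_{p_{\ell+1}}$.
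\item For each $f\in\cK_\ell\cup\cF$ without a rejected vertex, form $f\setminus I_{p_{\ell+1}}$. Let $\cK_{\ell+1}$ consist of the inclusion-minimal sets among those with $h_{\ell+1}\le r$.
\end{enumerate}
\end{algo}

\subsection{Analysis}

\paragraph{Roadmap}
The danger is that condition (c) discards a circuit because one of its proper subsets, which is free, has become full. To exclude this, we need to bound the number of circuits through \emph{every} set of vertices, whereas Lemma~\ref{lem:insert} holds only in expectation. Section~\ref{sec:codegree} proves such a bound. Section~\ref{sec:onepass} analyzes one pass, and Section~\ref{sec:finish} completes the proof.

\subsubsection{Circuits through a given set}\label{sec:codegree}

\begin{lemma}\label{lem:codegree}
Fix $0<p<1$. With probability at least $1-n^{-c-2}$, every nonempty set $S$ satisfies
\[
 \sum_{C\supseteq S}p^{|C\setminus S|}\le(2\lambda)^r,
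\]
where $C$ ranges over the circuits at time $p$.
\end{lemma}

\begin{proof}
For $\tau\le p$, let $X_\tau(S)$ be the sum of $p^{|C\setminus S|}$ over the circuits $C\supseteq S$ at time $\tau$. Let $\eta=p/(r\kappa)$, and call $0,\eta,2\eta,\dots,p$ the \emph{grid times}. For $1\le s\le r$, put $B_s=(2\lambda)^{r-s+1}$. We establish two facts for a fixed set $S$ of size $s$, where $1\le s<r$.

\paragraph{The sum is often small}
Let $\tau\ge\eta$ be a grid time. Given any history at time $\tau-\eta$, Lemma~\ref{lem:insert} yields
\[
 \E X_\tau(S)\le\sum_j\binom rj(p/\eta)^j=(1+r\kappa)^r\le\lambda.
\]
So $X_\tau(S)\le2\lambda$ with conditional probability at least $1/2$. Consequently, among any fixed $\kappa$ consecutive positive grid times there is one with $X_\tau(S)\le2\lambda$, except with probability $2^{-\kappa}$.

\paragraph{The sum cannot grow much}
Let $\sigma\le\tau$ be grid times. Condition on a history at time $\sigma$ in which $X_\sigma(S')\le B_{s+1}$ for all $S'\supseteq S$. For $v\in R_\sigma$, let $\xi_v=1$ if $v$ arrives by time $\tau$, and $\xi_v=p$ otherwise. Then $\E\xi_v\le(\tau-\sigma)/(1-\sigma)+p\le2p$.

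A circuit $C$ at time $\tau$ is determined by any of its parents $C'$ at time $\sigma$, since $C=C'\cap R_\tau$. Hence
\[
 X_\tau(S)\le\sum_{C'\supseteq S}\ \prod_{v\in C'\setminus S}\xi_v,
\]
where $C'$ ranges over the circuits at time $\sigma$. The sets $C'\setminus S$ satisfy the hypothesis of Lemma~\ref{lem:tail} with $\mu=2p$ and $B=2^rB_{s+1}$. Thus $X_\tau(S)\le2\lambda B_{s+1}=B_s$, except with probability $2^{-\kappa}$.

\paragraph{Combining the two facts}
There are at most $n^r$ sets $S$ and $\polylog n$ choices of grid times. With probability at least $1-n^{-c-2}$, none of the exceptional events occurs. In that case we show, by downward induction on $s$, that
\[
 X_\tau(S)\le B_s\quad\text{whenever }|S|=s\text{ and }\tau\ge(r-s)\kappa\eta\text{ is a grid time}.
\]
For $s=r$ the sum is at most one, and for larger sets it is zero. Let $s<r$. By the first fact, some grid time $\sigma\in(\tau-\kappa\eta,\tau]$ has $X_\sigma(S)\le2\lambda\le B_{s+1}$. Since $\sigma\ge(r-s-1)\kappa\eta$, the induction hypothesis gives $X_\sigma(S')\le B_{s+1}$ for all $S'\supsetneq S$. The second fact now gives $X_\tau(S)\le B_s$. Taking $\tau=p$ proves the lemma.
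\end{proof}

\begin{lemma}\label{lem:height}
With probability at least $1-n^{-c-1}$, for every $\ell$ with $p_\ell<1$ and every nonempty set $S$,
\begin{equation}\label{eq:height}
 \sum_{C\supseteq S}(2N_\ell)^{-h_\ell(C\setminus S)}\le\Lambda,
\end{equation}
where $C$ ranges over the circuits at time $p_\ell$.
\end{lemma}

\begin{proof}
Fix $\ell$, and condition on a history at time $p_\ell$ that satisfies the conclusion of Lemma~\ref{lem:codegree}. A vertex $v\in R_{p_\ell}$ has level $\ell+k$ with probability at most
\[
 \frac{p_{\ell+k}-p_\ell}{1-p_\ell}\le p_{\ell+k}\le p_\ell N_\ell^k.
\]
Hence $\xi_v=(2N_\ell)^{-h_\ell(\{v\})}$ has expectation at most $p_\ell\sum_{k\ge1}2^{-k}=p_\ell$. Apply Lemma~\ref{lem:tail} to the sets $C\setminus S$, with $\mu=p_\ell$ and $B=(2\lambda)^r$. Since $2(r\kappa)^r\le\lambda$, inequality~\eqref{eq:height} fails with probability at most $2^{-\kappa}$. A union bound over the at most $n^r$ relevant sets $S$ and the $O(\log n)$ levels completes the proof.
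\end{proof}

\subsubsection{Correctness and memory of one pass}\label{sec:onepass}

Fix a pass $\ell$. Assume that the invariant holds before it, and that~\eqref{eq:height} holds. We drop the subscript $\ell$. Circuits and free sets refer to time $p=p_\ell$.

By condition (c), a set $U$ with $r<h(U)\le2r$ never has more than $G^{2r-h(U)}$ proper supersets in $\cF$. Allowing for $U$ itself, we obtain
\begin{equation}\label{eq:cap}
 |\{f\in\cF:f\supseteq U\}|\le2G^{2r-h(U)}.
\end{equation}
Also, every $f\in\cF$ contains a circuit, and by condition (b) every circuit inside $f$ has height greater than $r$.

\begin{lemma}\label{lem:found}
No free set ever becomes full. At the end of the pass, $\cK\cup\cF$ contains every circuit of height at most $2r$.
\end{lemma}

\begin{proof}
Let $T$ be free, with $r<h(T)\le2r$. Consider a set $f\in\cF$ that contains $T$, and a circuit $C\subseteq f$. We have $h(C)+h(T)>2r\ge h(f)$, so $C$ and $T$ intersect. Since $T$ is free, $C\setminus T$ is nonempty.

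Apply~\eqref{eq:cap} to each set $U=T\cup C$ that arises in this way, and group the circuits by $S=C\cap T$. The number of members of $\cF$ that contain $T$ is at most
\[
 2G^{2r-h(T)}\sum_{\emptyset\ne S\subseteq T}\ \sum_{C\supsetneq S}G^{-h(C\setminus S)}.
\]
In each term, $h(C\setminus S)\ge1$. As $G\ge2N\cdot2^{r+2}\Lambda$, inequality~\eqref{eq:height} bounds each inner sum by $2^{-r-2}$. If $T$ has any superset in $\cF$, then $|T|\le r$, so there are fewer than $2^r$ inner sums. Thus $T$ has at most $\frac12G^{2r-h(T)}$ supersets in $\cF$, and it is not full.

Now let $C$ be a circuit with $r<h(C)\le2r$. It appears during the pass as the residual of some edge. It contains no other circuit, and all its proper subsets are free. It therefore satisfies (a), (b) and (c), and is stored. The circuits of height at most $r$ are in $\cK$.
\end{proof}

\begin{lemma}\label{lem:space}
Suppose that at most $2npN^{2r}+O(\log n)$ vertices arrive by time $p_{\ell+2r}$. Then $|\cK|+|\cF|\le n(\log n)^{O(r^3)}$.
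\end{lemma}

\begin{proof}
Let $Q$ be the number of circuits of height at most $2r$. Their vertices arrive by time $p_{\ell+2r}$. By~\eqref{eq:height} with $|S|=1$, each vertex lies in at most $\Lambda(2N)^{2r}$ of them. We have $|\cK|\le Q$, and~\eqref{eq:cap} gives $|\cF|\le2G^rQ$. Therefore
\begin{align*}
 |\cK|+|\cF|&\le3G^r\cdot\Lambda(2N)^{2r}\bigl(2npN^{2r}+O(\log n)\bigr)\\
 &\le(\log n)^{O(r^3)}\bigl(npN^{5r}+N^{3r}\bigr).
\end{align*}
The claim follows from~\eqref{eq:schedule}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:stream}}\label{sec:finish}

By~\eqref{eq:schedule} we have $p_r\le n^{-c-2}$, so with probability at least $1-n^{-c-1}$ no vertex has level at most $r$. In that case the invariant holds for $\ell=0$. By the Chernoff bound, the hypothesis of Lemma~\ref{lem:space} holds for all $\ell$ with probability at least $1-n^{-c-1}$. Assume that both of these events and the event of Lemma~\ref{lem:height} occur.

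\paragraph{Correctness}
Suppose that the invariant holds before pass $\ell$. A circuit at time $p_\ell$ whose vertices all have level $\ell+1$ has height at most $r$, so it belongs to $\cK_\ell$. Step (3) is therefore correct by Observation~\ref{obs:basic}(b).

Let $C$ be a circuit at time $p_{\ell+1}$ with $h_{\ell+1}(C)\le r$, and let $C'$ be a parent of $C$ at time $p_\ell$. The vertices of $C'\setminus C$ have level $\ell+1$ and are accepted. Hence
\[
 h_\ell(C')=h_{\ell+1}(C)+|C'|\le2r.
\]
By Lemma~\ref{lem:found}, $C'\in\cK_\ell\cup\cF$, so $C$ is among the sets formed in step (4). Conversely, no set formed in step (4) is free at time $p_{\ell+1}$. Such a set of height at most $r$ therefore contains a circuit of height at most $r$. It follows that step (4) produces exactly the circuits of height at most $r$, and the invariant is preserved. When $p_\ell$ reaches one, the algorithm holds the randomized greedy MIS.

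\paragraph{Passes and space}
It takes $O(r)$ passes to reach $p_\ell\ge1/n$. From then on, each pass multiplies $\log(1/p_\ell)$ by at most $1-1/(5r)$. So $p_\ell\ge1/2$ after $O(r\log\log n)$ further passes, and one more pass suffices. Each stored set takes $O(r\log n)$ bits, and fullness can be tested by scanning $\cF$. The space bound follows from Lemma~\ref{lem:space}. \qed

\section{A Matching Lower Bound for Streams}\label{sec:lower}

We define a communication game, prove that it is hard, and then encode it as an instance of MIS.

\subsection{A Pointer Game}

The game is played on a forest with $J_0$ roots, which have depth $1$. For $1\le i\le t$, a node of depth $i$ has $K_i$ \emph{groups} of children, with $J_i$ children in each group. Such a node $v$ carries a label $X(v)\in[K_i]$. The leaves have depth $t+1$ and carry labels in $\{0,1\}$. All labels are independent and uniform.

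The roots are \emph{active}. If an inner node $v$ is active, then so are its children in group $X(v)$. Thus $a_i=J_0J_1\cdots J_{i-1}$ nodes of depth $i$ are active.

There are $t+1$ players, and player $i$ holds the collection $X_i$ of labels at depth $i$. In each of $t$ rounds, the players $t+1,t,\dots,1$ write messages of fixed length on a blackboard, in this order. A referee who sees the blackboard and $X_1,\dots,X_t$ must then output the labels of all active leaves.

\begin{lemma}\label{lem:game}
If a protocol writes $M$ bits in total and succeeds with probability at least $2/3$, then
\[
 M\ge\frac1{36t^2}\min_{1\le i\le t}K_ia_{i+1}.
\]
\end{lemma}

\begin{proof}
By averaging, we may assume that the protocol is deterministic. The inputs that lead to a given prefix of the transcript form a product set. Hence $X_1,\dots,X_{t+1}$ remain independent given any prefix, and the conditional law of $X_i$ changes only when player $i$ writes.

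For $i\le t$, let $\Pi_i$ be the transcript just before player $i$ writes in round $i$. Let $\Pi_{t+1}$ be the entire transcript. For a node $v$ of depth $i$, let $\theta(v)$ be the total variation distance between the law of $X(v)$ given $\Pi_i$ and the uniform law. Let $\varepsilon_i$ be the expectation of the average of $\theta(v)$ over the active nodes of depth $i$. Player $1$ has not written in $\Pi_1$, so $\varepsilon_1=0$.

Fix $i\le t$. Player $i+1$ does not write between $\Pi_i$ and $\Pi_{i+1}$. For a node $u$ of depth $i+1$, the law of $X(u)$ is therefore the same given either transcript, and $\theta(u)$ is a function of $\Pi_i$. By Pinsker's inequality and the independence of the labels,
\begin{equation}\label{eq:info}
 \E\sum_u\theta(u)^2\le\sum_u\mathrm I\bigl(X(u);\Pi_i\bigr)\le\mathrm I(X_{i+1};\Pi_i)\le M,
\end{equation}
where $u$ ranges over all nodes of depth $i+1$ and $\mathrm I$ denotes mutual information.

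Condition on $\Pi_i$ and $X_1,\dots,X_{i-1}$. This fixes the active nodes of depth $i$ and the values of $\theta$ at depths $i$ and $i+1$. The label of an active node $v$ of depth $i$ is still at distance $\theta(v)$ from uniform. The expected average of $\theta$ over the active children of $v$ thus exceeds its average over all children of $v$ by at most $\theta(v)$. The active nodes of depth $i$ have $K_ia_{i+1}$ children altogether. By the Cauchy--Schwarz inequality, the average of $\theta$ over these children is at most $\bigl(\sum_u\theta(u)^2/(K_ia_{i+1})\bigr)^{1/2}$. Taking expectations and using~\eqref{eq:info}, we get
\[
 \varepsilon_{i+1}\le\varepsilon_i+\sqrt{\frac{M}{K_ia_{i+1}}}.
\]

Given the referee's view, its answer for an active leaf $u$ is correct with probability at most $1/2+\theta(u)$. The protocol therefore succeeds with probability at most $1/2+\varepsilon_{t+1}$. So $\varepsilon_{t+1}\ge1/6$, and one of the $t$ square roots is at least $1/(6t)$.
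\end{proof}

\subsection{Families of Curves}

\begin{lemma}\label{lem:curves}
Let $s,d\ge1$ and $w\ge2$ be integers. There is a family of maps $P:[w]\to[sw^r]^d$, called \emph{curves}, whose coordinates are polynomials of degree less than $r$, and which is divided into $K$ groups of $J$ curves each, with
\[
 K\ge\left(\frac{s^d}{ds^2}\right)^{r-1},\qquad J\ge\frac{s^d}{(ds^2)^{r-1}}.
\]
Distinct curves are distinct as polynomials, and the following hold.
\begin{enumerate}[(i)]
\item Two curves in the same group differ at every $\alpha\in[w]$.
\item Fix a group and a curve $P'$ of the family. Suppose that, for each of $r$ distinct values $\alpha$, some curve $P$ of the group has $P(\alpha)=P'(\alpha)$. Then $P'$ belongs to the group.
\end{enumerate}
\end{lemma}

\begin{proof}
Inner products of vectors in $[s]^d$ lie in $[ds^2]$. Hence some set $Z\subseteq[s]^d$ of at least $s^d/(ds^2)$ vectors has a common Euclidean norm. We form one group for each $z=(z_1,\dots,z_{r-1})\in Z^{r-1}$. By the pigeonhole principle, there is a set $A_z\subseteq[s]^d$ of $J=\lceil s^d/(ds^2)^{r-1}\rceil$ vectors on which each function $a\mapsto\langle a,z_k\rangle$ is constant. The group consists of the curves
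\[
 P_{a,z}(\alpha)=a+\sum_{k=1}^{r-1}\alpha^kz_k\qquad(a\in A_z).
\]
Their coordinates are at most $s(1+w+\dots+w^{r-1})\le sw^r$, and (i) is immediate.

For (ii), let the group be that of $z$, let $P'=P_{a',z'}$, and fix $k\in[r-1]$. The polynomial $\langle P_{a,z}(\alpha),z_k\rangle$ is the same for all $a\in A_z$. It agrees with $\langle P'(\alpha),z_k\rangle$ at $r$ points, so the two polynomials are equal. Their coefficients of $\alpha^k$ give $\langle z'_k,z_k\rangle=\langle z_k,z_k\rangle$. Since $z'_k$ and $z_k$ have the same norm, $z'_k=z_k$. Thus $z'=z$.
\end{proof}

\subsection{Encoding the Game as a Hypergraph}

Fix $d$ and $s_1,\dots,s_t$, and let $w=r^t$. For each $i\le t$, take the family of Lemma~\ref{lem:curves} with $s=s_i$. Let $K_i$ and $J_i$ be its parameters, and let $\Omega_i=[s_iw^r]^d$. We identify the children of each node of depth $i$ with these curves, respecting the groups. Define vertex sets
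\[
 V_{t+1}=[r],\qquad V_i=[r]\times\Omega_i\times V_{i+1}.
\]
The \emph{layer} of a vertex is the tuple of its coordinates from $[r]$. For $i\ge1$, the set $V_{i+1}$ has at most $w$ layers. We number them, and write $\alpha(u)\in[w]$ for the number of the layer of $u$.

To each node $v$ of depth $i$ we assign a hypergraph $H_v$ on $V_i$. Each of its edges will have $r$ vertices, all in distinct layers.

\begin{algo}{The hypergraph $H_v$}
\begin{itemize}
\item[-] If $v$ is a leaf, then $H_v$ has the single edge $[r]$ when $X(v)=1$, and no edge otherwise.
\item[-] Otherwise, call $\{\beta\}\times\Omega_i\times V_{i+1}$ \emph{copy} $\beta$. For every $\beta\in[r]$ and every child $P$ of $v$, embed the hypergraph of that child by the map
\[
 u\longmapsto\bigl(\beta,\,P(\alpha(u)),\,u\bigr).
\]
\item[-] A vertex is \emph{good} if it lies in the image of a child from group $X(v)$, and \emph{bad} otherwise. Add every set that consists of one bad vertex from each of the $r$ copies. These are the \emph{selector edges} of $v$.
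\end{itemize}
\end{algo}

Both kinds of edges have their vertices in distinct layers. Two different curves agree at fewer than $r$ points, so no edge is created twice.

\begin{lemma}\label{lem:decode}
Let $v$ be an inner node, and let $I$ be an MIS of $H_v$. Some copy contains no bad vertex of $I$. In every such copy, $I$ restricts to an MIS of the hypergraph of each child in group $X(v)$.
\end{lemma}

\begin{proof}
If every copy contained a bad vertex of $I$, then $I$ would contain a selector edge. Fix a copy that contains none, and fix a child $P$ in group $X(v)$. The restriction of $I$ to the image of this child is independent.

Let $x\notin I$ be a vertex of this image. As $I$ is maximal, there is an edge $e\ni x$ with $e\setminus\{x\}\subseteq I$. Since $x$ is good, $e$ is not a selector edge. So $e$ lies in the chosen copy, and it is the image of an edge of some child $P'$. All its vertices are good. Thus, at each of $r$ distinct layer numbers, $P'$ agrees with a curve of group $X(v)$. By Lemma~\ref{lem:curves}(ii), $P'$ is in that group. The images of $P$ and $P'$ both contain $x$, so $P'=P$ by Lemma~\ref{lem:curves}(i). Hence $x$ cannot be added to the restriction, which is therefore maximal.
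\end{proof}

Let $H$ be the disjoint union of the hypergraphs of the $J_0$ roots. Given an MIS of $H$ and the labels $X_1,\dots,X_t$, repeated use of Lemma~\ref{lem:decode} yields an MIS for every active leaf. That MIS has size $r-1$ if the leaf has label $1$, and size $r$ otherwise.

The embeddings do not depend on any label. Hence player $i\le t$ can generate the images in $H$ of the selector edges of depth $i$, and player $t+1$ can generate the images of the leaf edges. Arrange the stream in the order of the players $t+1,t,\dots,1$. By writing the memory state on the blackboard, the players turn a $t$-pass algorithm with space $S$ into a protocol with $M\le t(t+1)S$. Lemma~\ref{lem:game} gives
\begin{equation}\label{eq:space}
 S\ge\frac1{72t^4}\min_{1\le i\le t}K_iJ_0J_1\cdots J_i.
\end{equation}

\subsection{Choosing the Parameters}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $L=\log b$, $d=\lceil\sqrt L\rceil$, and $L'=L-2t^2rd\log r$. The hypothesis on $b$ gives $L'\ge0$. Define
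\[
 x_i=(1+\delta)(1-1/r)^i-\delta\qquad(0\le i\le t).
\]
Then $x_0=1$, $x_t=0$, and $(r-1)(x_{i-1}-x_i)=x_i+\delta$. The nonnegative numbers $\nu_i=(x_{i-1}-x_i)L'$ therefore satisfy
\begin{equation}\label{eq:nu}
 \sum_{j=1}^t\nu_j=L',\qquad(r-1)\nu_i+\sum_{j=1}^i\nu_j=(1+\delta)L'.
\end{equation}
We choose $s_i=2^{\lfloor\nu_i/d\rfloor}$ and $J_0=\lfloor n/b\rfloor\ge n/(2b)$.

\paragraph{Number of vertices}
We have
\[
 |V_1|=r^{t+1}\prod_{i=1}^t(s_ir^{tr})^d\le r^{t+1+t^2rd}\,2^{L'}\le b.
\]
So $H$ has at most $n$ vertices, and its components have at most $b$. We add isolated vertices to reach exactly $n$.

\paragraph{Space}
Since $\nu_i\le L\le d^2$, we have $\log(ds_i^2)\le3d$. Also $\log s_i^d\ge\nu_i-d$. Lemma~\ref{lem:curves} gives
\[
 \log K_i\ge(r-1)\nu_i-4rd,\qquad\log J_i\ge\nu_i-3rd.
\]
By~\eqref{eq:nu}, and because $1+\delta\le r$,
\[
 \log(K_iJ_1\cdots J_i)\ge(1+\delta)L'-7trd\ge(1+\delta)L-O(r^2t^2\log r\cdot\sqrt L).
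\]
Substituting this into~\eqref{eq:space} proves the theorem.
\end{proof}

\paragraph{Remark}
The exponents $x_i$ also arise on the algorithmic side. For $p=n^{-x_{i-1}}$ and $q=n^{-x_i}$, the quantity $nq(q/p)^{r-1}$, which bounds the size of a batch in Corollary~\ref{cor:batch}, equals $n^{1+\delta}$. One depth of the hard instance thus corresponds to one batch of the greedy algorithm.

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
For $r\le(\log n)^{1/20}$, the space in Theorem~\ref{thm:stream} is at most $n2^{\sqrt{\log n}}$. For fixed $r$ it is $n\polylog n$. This gives the upper bounds.

For the lower bound, let $b=\lfloor n^{1/r}\rfloor$, so that $L=\log b\ge\frac12(\log n)^{19/20}$. The hard instances then have at most $(n/b)\,b^r\le n^2$ edges. Take
\[
 t=\left\lfloor\tfrac14(r-1)\ln L\right\rfloor=\Theta(r\log\log n).
\]
We have
\[
 r^2t^2\log r=O\bigl((\log n)^{1/5}(\log\log n)^3\bigr)=o(L^{1/4}).
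\]
In particular, the hypothesis of Theorem~\ref{thm:lower} holds. Moreover,
\[
 \delta\ge\left(1+\frac1{r-1}\right)^{-t}\ge e^{-t/(r-1)}\ge L^{-1/4}.
\]
A $t$-pass algorithm therefore needs space $n2^{(1-o(1))L^{3/4}}$, which exceeds $n2^{\sqrt{\log n}}$.
\end{proof}

\end{document}
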